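\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{mainthmA}{Theorem A}
\newtheorem*{mainthmB}{Theorem B}
\newtheorem*{mainthmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\Sphere}{\mathbb S}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\re}{\operatorname{Re}}
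\newcommand{\im}{\operatorname{Im}}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bq}{\mathbf q}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\dd}{\,d}

\title[Knotted Minimal Tori and Self-Shrinkers]
{Knotted Minimal Tori and Self-Shrinkers in Codimension Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct embedded minimal tori of arbitrarily large area in the round
four-sphere. They are linearly full, move in one-parameter families of
noncongruent surfaces, and represent infinitely many knot types. Hence the
Lawson conjecture, the Choi--Wang area bound and the Choi--Schoen compactness
theorem all fail in $\Sphere^4$. The tori are generated by the closed profiles
of an integrable system, and embeddedness comes from a choice of prime closing
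order. We also construct knotted self-shrinking tori of mean curvature flow in
$\RR^4$. More generally, for every $n\geq2$ the spins of infinitely many torus
knots are closed embedded self-shrinkers in $\RR^{n+2}$. The same argument
gives minimal embeddings of $S^1\times S^{k_1}\times S^{k_2}$ in
$\Sphere^{k_1+k_2+3}$ with unbounded volume and with torus-knot groups.
\end{abstract}

\maketitle

\section*{Introduction}

Embeddedness places strong restrictions on a closed minimal surface in
$\Sphere^3$. Such a surface is unknotted \cite{Lawson1970b}, its area is
bounded in terms of its genus \cite{ChoiWang}, and the surfaces of a given
genus form a compact space \cite{ChoiSchoen}. In genus one, Brendle
\cite{Brendle} proved Lawson's conjecture that the Clifford torus is the only
example. This paper asks what remains of these results in codimension two.

In $\Sphere^5$ a generic immersed surface is embedded, and uniqueness and
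compactness are known to fail for tori \cite{Haskins,LiZhang}. The four-sphere
is the borderline case. There double points are stable under perturbation, and
embeddedness still has force: an embedded minimal two-sphere is totally
geodesic \cite{Ruh}, although immersed ones abound. Immersed minimal tori in
$\Sphere^4$ have been studied since Lawson's bipolar construction
\cite{Lawson1970a}. Ferus--Pedit \cite{FerusPedit} treated those with a circle
symmetry, and the general theory is in \cite{FPPS}. Embedded surfaces of other
topological types were found recently. Karpukhin--Kusner--McGrath--Stern
\cite{KKMS} embedded every closed nonorientable surface minimally in
$\Sphere^4$ with area less than $8\pi$, and Caniato \cite{Caniato} obtained
negatively curved embedded examples of large genus. To our knowledge the
following questions have remained open.
\begin{quote}
Is the Clifford torus the only embedded minimal torus in $\Sphere^4$? If not,
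is every such torus unknotted? Does the topology of a closed embedded minimal
surface in $\Sphere^4$ bound its area?
\end{quote}
All three answers are negative. Recall that a torus in $\Sphere^4$ is
\emph{unknotted} if it bounds a solid torus, in which case its complement has
fundamental group $\ZZ$.

\begin{mainthmA}[Embedded minimal tori in the four-sphere]
There is an infinite set $\cN$ of primes and, for each $N\in\cN$, a
real-analytic family $\Sigma_{N,\sigma}$, $0<\sigma<\sigma_N$, of embedded
minimal tori in $\Sphere^4$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item No $\Sigma_{N,\sigma}$ lies in a great three-sphere, and distinct values
of $\sigma$ give noncongruent tori.
\item As $N\to\infty$, one has $\Area(\Sigma_{N,\sigma})=2\pi^2N+o(1)$, and the
second fundamental forms satisfy $|\II|^2\to2$ uniformly.
\item The group $\pi_1(\Sphere^4\setminus\Sigma_{N,\sigma})$ is the group of a
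classical knot whose Alexander polynomial has degree at least $N-1$.
\end{enumerate}
\end{mainthmA}

Thus the tori are knotted and fall into infinitely many topological isotopy
classes. Compactness fails even under a uniform curvature bound. By the
Yang--Yau inequality \cite{YangYau}, the first Laplace eigenvalues tend to
zero. Neither the genus nor the ambient dimension can be lowered, by
\cite{Ruh} and \cite{Brendle}.

The method comes from the work of Li and Zhang \cite{LiZhang} on spiral minimal
products. They reduce minimality to an integrable weighted-geodesic equation
for a profile curve and show that its phase map has full rank. They then
obtain embeddings by choosing profiles of prime closing order near a steady
solution, so that a small phase difference separates the branches that might
meet. Their profiles have one oscillating magnitude and two phases, and their
embedded special Legendrian tori lie in $\Sphere^5$. To reach $\Sphere^4$ we
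use two oscillating magnitudes and one phase.

\begin{definition}[Profile in the four-sphere]\label{df:profile}
Consider a surface in $\Sphere^4\subset\RR\oplus\CC\oplus\CC$ of the form
\begin{equation}\label{eq:X}
 X(\tau,y)=\bigl(z_0(\tau),\,e^{iy}z_1(\tau),\,e^{2iy}z_2(\tau)\bigr),
 \qquad z_1z_2\neq0 .
\end{equation}
Its \emph{phase} is $\psi=2\arg z_1-\arg z_2$, and its \emph{profile} is the
curve
\[
 \gamma=\bigl((z_0,|z_1|,|z_2|),\psi\bigr)
 \quad\text{in}\quad V:=D\times(\RR/2\pi\ZZ),
\]
where $D$ is the open disc $\{(z_0,r_1,r_2)\in\Sphere^2:r_1,r_2>0\}$.
\end{definition}

The minimal surfaces of the form \eqref{eq:X} belong to the class of
\cite{FerusPedit}. They are governed by the Neumann system, as observed by
Uhlenbeck \cite{Uhlenbeck}, and we solve it by the classical separation in
elliptic coordinates; see \cite{Mumford}. What is new in Theorem A is the
selection of embedded and knotted surfaces in this class.

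Near the Clifford torus a closed profile resembles a Lissajous curve wound
around a solid torus. Knots of this kind were studied in
\cite{LammObermeyer,SoretVille}. As for Lissajous knots \cite{BHJS}, a phase
shift between the two oscillations removes one class of double points. In our
nonlinear problem a second class is unaffected by the shift, and closing the
profile uses up every other continuous parameter. We exclude this class
arithmetically, by taking a prime closing order $N$ and making the nonlinear
part of the phase smaller than $2\pi/N$.

We next turn to self-shrinkers, the submanifolds of Euclidean space with
$\mathbf H=-x^\perp$, which model the singularities of mean curvature flow.
Mramor--Wang \cite{MramorWang} proved that closed embedded self-shrinkers in
$\RR^3$ are unknotted, and Ding--Xin \cite{DingXin} bounded their Gaussian area
in terms of the genus. In $\RR^4$ there are many immersed self-shrinking tori,
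such as products of Abresch--Langer curves \cite{AbreschLanger} and the
Lagrangian tori in \cite{Anciaux,CastroLerma}. We know of no earlier knotted
example.

\begin{mainthmB}[Knotted self-shrinkers]
For every $n\geq2$ there is $\varepsilon_0>0$ with the following property. If
$p,q$ are coprime positive integers and
\begin{equation}\label{eq:window}
 \frac1{\sqrt2}-\varepsilon_0<\frac pq<\frac1{\sqrt2},
\end{equation}
then there is an embedded self-shrinker
$S^1\times S^{n-1}\hookrightarrow\RR^{n+2}$ obtained by spinning a $(p,q)$
torus knot. Its complement has fundamental group
$\langle a,b\mid a^p=b^q\rangle$. As $p/q\to1/\sqrt2$, the second fundamental
forms remain bounded and the Gaussian areas tend to infinity.
\end{mainthmB}

Here spinning means rotating a knot in the half-space $\CC\times(0,\infty)$
about the boundary plane, as in Artin's construction \cite{Artin}. For $n=2$,
tori of infinitely many knot types in $\RR^4$ therefore contract to a point
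under mean curvature flow without changing shape.

The same calculation applies to minimal submanifolds of spheres.

\begin{mainthmC}[Knotted minimal products]
Let $k_1,k_2\geq1$ and $n=1+k_1+k_2$. There is $\varepsilon_0>0$ such that,
for all coprime positive $p,q$ satisfying \eqref{eq:window}, there is a minimal
embedding $S^1\times S^{k_1}\times S^{k_2}\hookrightarrow\Sphere^{n+2}$ whose
complement has fundamental group $\langle a,b\mid a^p=b^q\rangle$. As
$p/q\to1/\sqrt2$, the second fundamental forms remain bounded and the volumes
tend to infinity.
\end{mainthmC}

By Theorems A and C, in every dimension $n\geq2$ a single closed manifold has
minimal embeddings in $\Sphere^{n+2}$ of unbounded volume and of infinitely
many isotopy classes. For an earlier equivariant construction in codimension
two, concerned with exotic spheres, see Hsiang--Hsiang--Sterling \cite{HHS}.

The proofs of Theorems B and C do not use integrability. The two magnitudes
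now have equal linear frequencies, and the averaging method of Weinstein and
Moser \cite{Weinstein,Moser} yields a periodic motion along a small oval. The
profile then lies on a torus of revolution, so it is embedded whenever it
closes.

\section{Separation of Variables and the Phase Map}\label{se1}

This section gives a three-parameter family of minimal immersions of the form
\eqref{eq:X}. We verify minimality directly and then describe the phase near
the Clifford torus.

\subsection{Two oscillators}

Throughout Sections \ref{se1}--\ref{se3}, put
\[
 s=\tfrac52,\qquad d=\tfrac32,\qquad (e_0,e_1,e_2)=(s,d,-d),
\]
so that $s-e_j=j^2$. Choose $A,B$ with $0<B<d<A<s$, and set
\[
 P(\xi)=(s-\xi)(\xi^2-A^2)(\xi^2-B^2),\qquad
 c=\sqrt{(A^2-d^2)(d^2-B^2)}.
\]
Then
\begin{equation}\label{eq:Pej}
 P(e_j)=-j^2c^2,\qquad j=0,1,2.
\end{equation}
Define the following functions of an angle $\varphi$:
\begin{equation}\label{eq:Omega}
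\begin{aligned}
 \hat u&=s-(s-A)\cos^2\varphi,&\qquad
 \Omega_1&=\tfrac12\sqrt{(\hat u+A)(\hat u^2-B^2)},\\
 \hat v&=B\cos\varphi,&
 \Omega_2&=\sqrt{(s-\hat v)(A^2-\hat v^2)}.
\end{aligned}
\end{equation}
A dot denotes $d/d\tau$. Let $\varphi_i$ solve
$\dot\varphi_i=\Omega_i(\varphi_i)$ with $\varphi_i(0)=0$. Each $\Omega_i$ is
positive, even and $2\pi$-periodic. Hence $\varphi_i$ is an odd diffeomorphism
of $\RR$, and
\[
 \varphi_i(\tau+T_i)=\varphi_i(\tau)+2\pi,\qquad
 T_i:=\int_0^{2\pi}\frac{d\varphi}{\Omega_i}.
\]
In particular,
\begin{equation}\label{eq:cos}
 \cos\varphi_i(\tau)=\cos\varphi_i(\tilde\tau)
 \quad\Longleftrightarrow\quad
 \tilde\tau\equiv\pm\tau\pmod{T_i}.
\end{equation}

For a \emph{shift} $\sigma\in\RR$, put $u(\tau)=\hat u(\varphi_1(\tau))$ and
$v(\tau)=\hat v(\varphi_2(\tau+\sigma))$. These functions take values in
$[A,s]$ and $[-B,B]$ respectively, and \eqref{eq:Omega} gives
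\begin{equation}\label{eq:sep}
 \dot u^2=P(u),\qquad \dot v^2=P(v).
\end{equation}
Finally, let
\begin{equation}\label{eq:z}
\begin{gathered}
 z_0=\tfrac12\sqrt{(s-A)(s-v)}\,\cos\varphi_1,\\
 z_1=\sqrt{\frac{(u-d)(d-v)}3}\,e^{i\theta_1},\qquad
 z_2=\sqrt{\frac{(u+d)(v+d)}{12}}\,e^{i\theta_2},
\end{gathered}
\end{equation}
where
\begin{equation}\label{eq:theta}
 \dot\theta_j=\frac{jc}2\left(\frac1{u-e_j}-\frac1{v-e_j}\right),
 \qquad\theta_j(0)=0,\qquad j=1,2.
\end{equation}

\subsection{Minimality}

\begin{proposition}[Separated minimal immersions]\label{pr:min}
The map $X:\RR^2\to\RR\oplus\CC\oplus\CC$ defined by \eqref{eq:X} and
\eqref{eq:z} is a minimal immersion into $\Sphere^4$, with area element
$\frac12(u^2-v^2)\dd\tau\dd y$. Its image lies in no linear hyperplane.
\end{proposition}

\begin{proof}
Put $\rho=u+v>0$, $f(\xi)=(\xi-u)(\xi-v)$ and $\Pi(\xi)=\prod_j(\xi-e_j)$.
The values of $d\Pi/d\xi$ at $e_0,e_1,e_2$ are $4,-3,12$. Thus \eqref{eq:z}
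says that
\begin{equation}\label{eq:partial}
 \frac{f(\xi)}{\Pi(\xi)}=\sum_{j=0}^2\frac{|z_j|^2}{\xi-e_j}.
\end{equation}
Expansion at $\xi=\infty$ gives $\sum|z_j|^2=1$ and $\sum e_j|z_j|^2=s-\rho$.
Therefore $|X|=1$ and $|X_y|^2=\sum j^2|z_j|^2=\rho$.

Define a new variable $x$ by $dx=\frac12(u-v)\dd\tau$, and let a prime denote
$\partial/\partial x$ at fixed $\xi$. We claim that the polynomial
\[
 Q(\xi):=2ff''-(f')^2+4P(\xi)-4(s-\xi-2\rho)f^2
\]
vanishes. The polynomials $f'$ and $f''$ have degree at most one in $\xi$.
Both $P$ and $(s-\xi-2\rho)f^2$ begin with $-\xi^5+s\xi^4$. Hence
$\deg Q\leq3$. At $\xi=u$ we have $f=0$ and $f'=-2\dot u$, so $Q(u)=0$ by
\eqref{eq:sep}. Moreover,
\[
 Q'=2ff'''-4\bigl((s-\xi-2\rho)f^2\bigr)'
\]
is divisible by $f$. Differentiating the identity $Q(u)=0$ therefore gives
$u'\,\partial_\xi Q(u)=0$. Since $u'$ has isolated zeros, $u$ is a double root
of $Q$ for every $x$. The same argument applies to $v\neq u$, and the claim
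follows.

For $j=1,2$, equation \eqref{eq:theta} reads $\theta_j'=-jc/f(e_j)$. Thus
\begin{equation}\label{eq:momenta}
 |z_1|^2\theta_1'=\frac c3,\qquad |z_2|^2\theta_2'=-\frac c6.
\end{equation}
Each $|z_j|^2$ is a constant multiple of $f(e_j)$. By \eqref{eq:momenta},
\eqref{eq:Pej} and $Q(e_j)=0$, wherever $z_j\neq0$ we have
\[
 \frac{z_j''}{z_j}
 =\left.\frac{2ff''-(f')^2-4j^2c^2}{4f^2}\right|_{\xi=e_j}
 =j^2-2\rho,\qquad j=0,1,2.
\]
The zeros of $z_0$ are isolated, so $X_{xx}+X_{yy}=-2\rho X$ everywhere.
Taking the inner product with $X$ gives $|X_x|^2+|X_y|^2=2\rho$, whence
$|X_x|^2=\rho$. By \eqref{eq:momenta},
$X_x\cdot X_y=\frac c3-2\cdot\frac c6=0$. Thus $X$ is a conformal harmonic
immersion into $\Sphere^4$ with metric $\rho(dx^2+dy^2)$. It is therefore
minimal and has the stated area element.

If a linear function vanishes on the image, then so do its Fourier components
in $y$. No $z_j$ is identically zero, so the function is zero.
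\end{proof}

\subsection{The phase map near the Clifford torus}

By \eqref{eq:theta}, the phase $\psi=2\theta_1-\theta_2$ satisfies
\[
 \dot\psi=g_1(\varphi_1(\tau))+g_2(\varphi_2(\tau+\sigma))>0,\qquad
 g_1=\frac{3c}{\hat u^2-d^2},\quad g_2=\frac{3c}{d^2-\hat v^2}.
\]
Set
\[
 \omega_i=\frac1{T_i}\int_0^{2\pi}\frac{g_i}{\Omega_i}\dd\varphi,\qquad
 \omega=\omega_1+\omega_2,\qquad
 E_i(\tau)=\int_0^\tau\bigl(g_i(\varphi_i(t))-\omega_i\bigr)\dd t.
\]
Then $E_i$ is $T_i$-periodic, and
\begin{equation}\label{eq:psi}
 \psi(\tau)=\omega\tau+E_1(\tau)+E_2(\tau+\sigma)-E_2(\sigma).
\end{equation}
We replace $(A,B)$ by $\lambda=(\lambda_1,\lambda_2)$, where
\[
 A=s(1-\lambda_1),\qquad B^2=s^2\lambda_2.
\]
At $\lambda=0$ the formulas above become
\begin{equation}\label{eq:Clifford}
 X(\tau,y)=\frac1{\sqrt2}\bigl(0,\,e^{i(y+5\tau/2)},\,e^{i(2y-5\tau/4)}\bigr),
\end{equation}
which parametrizes the Clifford torus.

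\begin{definition}[Phase map]
The \emph{phase map} is
\[
 \nu(\lambda)=\left(\frac{2\pi}{\omega T_1},\frac{2\pi}{\omega T_2}\right).
\]
Its $i$th component is the mean number of periods of the $i$th oscillator per
turn of $\psi$. It does not depend on $\sigma$.
\end{definition}

\begin{lemma}[Full rank and small phase error]\label{lm:phase}
The functions $T_1,T_2,\omega$ and $\nu$ extend real analytically to a
neighborhood of $\lambda=0$. One has $\omega(0)=s^2$ and
\begin{equation}\label{eq:nu}
 \nu(\lambda)=\left(\frac1{\sqrt5}\Bigl(1+\frac{\lambda_1}8\Bigr),\
 \sqrt{\frac25}\Bigl(1+\frac{\lambda_2}{16}\Bigr)\right)+O(|\lambda|^2).
\end{equation}
There is a constant $C_0$ such that $\sup|E_i|\leq C_0\lambda_i$ for $i=1,2$
and all sufficiently small $\lambda_1,\lambda_2>0$.
\end{lemma}

\begin{proof}
See Appendix \ref{ap1}.
\end{proof}

The oscillations of $z_0$ and $v$ have amplitudes of order $\sqrt{\lambda_1}$
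and $\sqrt{\lambda_2}$. The next section depends on the fact that the phase
errors $E_i$ are quadratic in these amplitudes.

\section{Prime Closing and Embeddedness}\label{se2}

Rational values of the phase map give tori. We find a sufficient condition for
such a torus to be embedded, and then satisfy it along a sequence of primes.

\subsection{Closing and noncrossing}

Suppose that $\lambda_1,\lambda_2>0$ and that
\begin{equation}\label{eq:rational}
 \nu(\lambda)=\left(\frac{a_1}N,\frac{a_2}N\right),\qquad
 N\text{ prime},\quad a_i\in\ZZ,\quad 0<a_i<N.
\end{equation}
Put
\[
 L=\frac{2\pi N}\omega=a_1T_1=a_2T_2.
\]
The functions $z_0$, $|z_j|$ and $\dot\theta_j$ are $L$-periodic, and
$\psi(\tau+L)=\psi(\tau)+2\pi N$. So the profile is a closed curve
$\gamma:\RR/L\ZZ\to V$.

Let $\Theta=\theta_1(L)$. Both terms of \eqref{eq:theta} are integrated over
whole periods, so $\Theta$ is independent of $\sigma$. Since
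$\theta_2(L)=2\Theta-2\pi N$, we have $X(\tau+L,y)=X(\tau,y+\Theta)$. Hence
$X$ descends to the torus
\begin{equation}\label{eq:torus}
 \RR^2\big/\bigl(\ZZ(0,2\pi)+\ZZ(L,-\Theta)\bigr).
\end{equation}

\begin{proposition}[Embeddedness criterion]\label{pr:emb}
In addition to \eqref{eq:rational}, assume that
\begin{equation}\label{eq:criterion}
 2\sigma\notin T_1\ZZ+T_2\ZZ,\qquad
 \sup|E_i|<\frac\pi N\quad(i=1,2).
\end{equation}
Then $\gamma:\RR/L\ZZ\to V$ is an embedding, and $X$ embeds the torus
\eqref{eq:torus}.
\end{proposition}

\begin{proof}
The profile is regular because $\dot\psi>0$. Suppose that
$\gamma(\tau)=\gamma(\tilde\tau)$. By \eqref{eq:partial}, the magnitudes
$|z_j|$ determine the two roots $u>v$ of $f$. The values of $v$ and $z_0$ in
turn determine both cosines in \eqref{eq:Omega}. By \eqref{eq:cos},
\[
 \tilde\tau\equiv\pm\tau\pmod{T_1},\qquad
 \tilde\tau+\sigma\equiv\pm(\tau+\sigma)\pmod{T_2},
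\]
with independent signs. If both signs are negative, subtraction gives
$2\sigma\in T_1\ZZ+T_2\ZZ$, which is excluded.

Thus $\tilde\tau-\tau=kT_i$ for some $i\in\{1,2\}$ and $k\in\ZZ$. The term
$E_i$ in \eqref{eq:psi} takes the same value at both times, and
$\omega T_i=2\pi N/a_i$. Estimating the other error term by
\eqref{eq:criterion}, we get
\[
 \left|\frac{\psi(\tilde\tau)-\psi(\tau)}{2\pi}-\frac{Nk}{a_i}\right|
 <\frac1N<\frac1{a_i}.
\]
The first fraction is an integer, so the expression between the bars belongs
to $a_i^{-1}\ZZ$. It must be zero. Hence $a_i$ divides $Nk$. Since $N$ is
prime and $0<a_i<N$, it divides $k$. Therefore $\tilde\tau-\tau\in L\ZZ$.

Now let $X(\tau,y)=X(\tilde\tau,\tilde y)$. Then
$\gamma(\tau)=\gamma(\tilde\tau)$, and after a lattice translation we may
assume $\tilde\tau=\tau$. Since $z_1(\tau)\neq0$, it follows that
$\tilde y-y\in2\pi\ZZ$. So $X$ is an injective immersion of a compact surface.
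\end{proof}

\subsection{Selection of the primes}

We use Vinogradov's theorem \cite{Vinogradov}: for every irrational $\alpha$,
the sequence $N\alpha$, with $N$ running through the primes, is uniformly
distributed modulo one. If $1,\alpha_1,\alpha_2$ are linearly independent over
$\QQ$, this applies to every nonzero integer combination of
$\alpha_1,\alpha_2$. By Weyl's criterion, $(N\alpha_1,N\alpha_2)$ is then
uniformly distributed in $\RR^2/\ZZ^2$.

\begin{proposition}[Prime returns]\label{pr:primes}
There are an infinite set $\cN$ of odd primes and parameters $\lambda(N)$,
$N\in\cN$, with positive components, such that \eqref{eq:rational} holds with
$a_1$ and $a_2$ even, and $N|\lambda(N)|\to0$ as $N\to\infty$.
\end{proposition}

\begin{proof}
Write $\nu(0)=(\nu_1^*,\nu_2^*)=(\sqrt5/5,\sqrt{10}/5)$. The numbers
$1,\nu_1^*/2,\nu_2^*/2$ are linearly independent over $\QQ$. Given
$0<\epsilon<1$, there are therefore infinitely many primes $N$ for which one
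can find even integers $a_1,a_2$ with
\[
 \epsilon<a_i-N\nu_i^*<2\epsilon,\qquad i=1,2.
\]
For large $N$ we have $0<a_i<N$. By \eqref{eq:nu} and the inverse function
theorem, the equation $\nu(\lambda)=(a_1/N,a_2/N)$ has a solution with
\[
 \lambda_1=\frac{8(a_1-N\nu_1^*)}{N\nu_1^*}+O(N^{-2}),\qquad
 \lambda_2=\frac{16(a_2-N\nu_2^*)}{N\nu_2^*}+O(N^{-2}).
\]
If $N$ is large in terms of $\epsilon$, then $0<N\lambda_i<60\epsilon$. Let
$\epsilon$ run through a sequence tending to zero, and choose one such prime
for each term, in increasing order.
\end{proof}

By Lemma \ref{lm:phase}, after finitely many primes are discarded, the second
condition in \eqref{eq:criterion} holds for all $N\in\cN$. The ratio $T_1/T_2$
is rational, so we may define $\sigma_N>0$ by
\begin{equation}\label{eq:sigmaN}
 \tfrac12T_1\ZZ+T_2\ZZ=2\sigma_N\ZZ.
\end{equation}
For $0<\sigma<\sigma_N$ the first condition in \eqref{eq:criterion} holds as
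well. We denote the resulting embedded minimal torus by $\Sigma_{N,\sigma}$,
and the image of its profile by $K_{N,\sigma}\subset V$. The embeddings have a
common domain \eqref{eq:torus} and depend real analytically on $\sigma$.

\section{Knot Groups and Congruence Classes}\label{se3}

Here we identify the group of the torus with the group of its profile. The
parity of $a_1$ and $a_2$ then forces the profile to be knotted. A study of
the symmetry group completes the proof of Theorem A.

\subsection{The group of the complement}

We use a standard consequence of transversality and van Kampen's theorem. Let
$S$ be a connected, properly embedded submanifold of a connected manifold $Y$.
Then $\pi_1(Y\setminus S)\to\pi_1(Y)$ is an isomorphism if $S$ has codimension
at least three. In codimension two it is surjective, and its kernel is normally
generated by a meridian of $S$.

Regard $V=D\times S^1$ as a standard open solid torus of revolution in
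$\Sphere^3=\RR^3\cup\{\infty\}$, with $\psi$ as the angle of revolution. Then
$K_{N,\sigma}$ is a classical knot.

\begin{lemma}[Reduction to the profile]\label{lm:group}
One has
$\pi_1(\Sphere^4\setminus\Sigma_{N,\sigma})\cong
\pi_1(\Sphere^3\setminus K_{N,\sigma})$.
\end{lemma}

\begin{proof}
Write $\Sigma$ and $K$ for the torus and the knot. Let $S_1,S_2$ be the great
two-spheres on which the first and the second complex coordinate vanish. They
miss $\Sigma$ and meet in two points. Their complement is $D\times\TT^2$, where
the coordinates on $\TT^2$ are the two arguments $\vartheta_1,\vartheta_2$. The
functions $2\vartheta_1-\vartheta_2$ and $\vartheta_1$ are also coordinates on
$\TT^2$. They identify this complement with $V\times S^1$, and $\Sigma$ with
$K\times S^1$. Hence
\[
 \pi_1\bigl(\Sphere^4\setminus(\Sigma\cup S_1\cup S_2)\bigr)
 =\pi_1(V\setminus K)\times\ZZ.
\]

Choose a closed disc $D_0\subset D$ whose interior contains the projection of
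$K$. Deleting the two points of $S_1\cap S_2$ does not affect
$\pi_1(\Sphere^4\setminus\Sigma)$. Restoring the rest of $S_j$ kills a
$\vartheta_j$-circle, with the other argument fixed, over a point of the
connected set $D\setminus D_0$. These two circles generate $\pi_1(\TT^2)$. The
effect is therefore to kill the factor $\ZZ$ and the longitude
$\{\mathrm{pt}\}\times S^1\subset V\setminus K$, where
$\mathrm{pt}\in D\setminus D_0$. This longitude is the meridian of the solid
torus complementary to $D_0\times S^1$ in $\Sphere^3$. By van Kampen's theorem
the quotient is $\pi_1(\Sphere^3\setminus K)$.
\end{proof}

We recall Murasugi's congruence for period two \cite{Murasugi}. Suppose that a
knot $K\subset\Sphere^3$ is invariant under the rotation through $\pi$ about an
unknotted axis disjoint from $K$. Let $l$ be the absolute value of its linking
number with the axis, and let $\overline K$ be the quotient knot. Then, up to a
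power of $t$, the Alexander polynomials satisfy
\begin{equation}\label{eq:Murasugi}
 \Delta_K(t)\equiv\Delta_{\overline K}(t)^2\,(1+t+\dots+t^{l-1})\pmod2.
\end{equation}
By the degree of a Laurent polynomial we mean the difference between its
largest and smallest exponents.

\begin{proposition}[Knottedness]\label{pr:knot}
The Alexander polynomial of $K_{N,\sigma}$ has degree at least $N-1$.
\end{proposition}

\begin{proof}
Since $a_1$ and $a_2$ are even, $L/2$ is an integer multiple of both $T_1$ and
$T_2$. Translation of $\tau$ by $L/2$ therefore fixes $z_0,|z_1|,|z_2|$. By
\eqref{eq:psi} it increases $\psi$ by $\pi N$, and $N$ is odd. So the knot is
invariant under rotation through $\pi$ about the axis of $V$. Its linking
number with this axis is $\pm N$. Since $\Delta_{\overline K}(1)=\pm1$, the
polynomial $\Delta_{\overline K}$ is nonzero modulo $2$. Now apply
\eqref{eq:Murasugi}.
\end{proof}

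\subsection{Dependence on the shift}

\begin{proposition}[Noncongruence]\label{pr:cong}
Let $\sigma,\tilde\sigma\in(0,\sigma_N)$. If $\Sigma_{N,\sigma}$ and
$\Sigma_{N,\tilde\sigma}$ are congruent, then $\sigma=\tilde\sigma$.
\end{proposition}

\begin{proof}
Let $H$ be the identity component of the stabilizer of $\Sigma_{N,\sigma}$ in
$\mathrm O(5)$. The torus spans $\RR^5$, so $H$ acts faithfully on it. A
connected group of conformal automorphisms of a torus consists of translations.
Thus $H$ is a compact abelian group of dimension at most two. It contains the
circle in \eqref{eq:X}, whose weights are $0,1,2$. Hence $H$ preserves the three
summands of $\RR\oplus\CC\oplus\CC$. If $H$ had dimension two, it would be
transitive and $|z_0|$ would be constant, which is false. So $H$ is this
circle, and the same holds for $\tilde\sigma$.

A congruence between the two tori thus normalizes the circle. It preserves
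each of the three summands, and hence each $|z_j|$. By \eqref{eq:partial}, the
pair $(u,v)$ has the same range on both tori. On $\Sigma_{N,\sigma}$ it takes
the value $(A,B\cos\varphi_2(\sigma))$ at $\tau=0$. On either torus, $u=A$
exactly when $\tau\in\frac12T_1\ZZ$. Consequently
\[
 \cos\varphi_2(\sigma)=\cos\varphi_2\bigl(\tilde\sigma+\tfrac k2T_1\bigr)
 \quad\text{for some }k\in\ZZ.
\]
By \eqref{eq:cos} and \eqref{eq:sigmaN}, one of $\sigma\pm\tilde\sigma$ lies in
$2\sigma_N\ZZ$. Both shifts belong to $(0,\sigma_N)$, so they are equal.
\end{proof}

\begin{proof}[Proof of Theorem A]
The tori are minimal and embedded by Propositions \ref{pr:min} and
\ref{pr:emb}. Part (i) follows from Propositions \ref{pr:min} and
\ref{pr:cong}, and part (iii) from Lemma \ref{lm:group} and Proposition
\ref{pr:knot}.

Both $u^2-v^2$ and $\omega$ equal $s^2+O(|\lambda|)$. Since
$N|\lambda(N)|\to0$,
\[
 \Area(\Sigma_{N,\sigma})=\pi\int_0^L(u^2-v^2)\dd\tau
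 =2\pi^2N\bigl(1+O(|\lambda|)\bigr)=2\pi^2N+o(1).
\]
As $\lambda\to0$, the functions $z_0$, $|z_j|$ and $\dot\theta_j$ converge to
their constant values in \eqref{eq:Clifford}. The convergence holds with all
derivatives, uniformly in $\tau$ and $\sigma$. These functions determine $X$ up
to a rotation, so $|\II|^2$ converges uniformly to its value $2$ on the
Clifford torus. This proves (ii).
\end{proof}

\begin{remark}
In the conformal coordinates $(x,y)$, the lattice of $\Sigma_{N,\sigma}$ is
generated by $(0,2\pi)$ and $\bigl(\frac12\int_0^L(u-v)\dd\tau,-\Theta\bigr)$.
It is independent of $\sigma$. Thus each family in Theorem A has a fixed
conformal type.
\end{remark}

\section{Resonant Profiles and Torus Knots}\label{se4}

This section proves Theorems B and C together, with notation independent of the
previous sections. We reduce both problems to a planar system close to the
isotropic oscillator. We then find a periodic orbit without double points and
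show that its phase increment varies with the amplitude.

\subsection{The weighted-geodesic equation}

Put $k_0=1$. We treat two cases.
\begin{enumerate}
\item[(G)] In the Gaussian case, $n\geq2$, $k_1=n-1$ and $\eta=0$. The base
$\cY$ is the quadrant $\{y_0,y_1>0\}\subset\RR^2$.
\item[(S)] In the spherical case, $n=1+k_1+k_2\geq3$ and $\eta=1/n$. The base
$\cY$ is the octant $\{y_0,y_1,y_2>0\}$ of the sphere $|y|^2=n$ in $\RR^3$.
\end{enumerate}
A regular curve $(y(t),\theta(t))$ in $\cY\times(\RR/2\pi\ZZ)$, again called a
profile, defines the immersion
\begin{equation}\label{eq:product}
 (t,\xi_1,\xi_2)\longmapsto
 \bigl(y_0e^{i\theta},\,y_1\xi_1,\,y_2\xi_2\bigr),
 \qquad\xi_j\in\Sphere^{k_j}.
\end{equation}
In case (G) the last component is omitted and the target is $\RR^{n+2}$. In
case (S) the target is the $(n+2)$-sphere of radius $\sqrt n$, which we rescale
at the end. Set
\[
 y_j^*=\sqrt{k_j},\qquad
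 F(y)=e^{(n-|y|^2)/2}\prod_j\left(\frac{y_j}{y_j^*}\right)^{k_j},\qquad
 \bar g=F^2\left(\frac{|dy|^2}{y_0^2}+d\theta^2\right).
\]

Self-shrinkers are the minimal submanifolds of the metric
$e^{-|x|^2/n}|dx|^2$, whose $n$-volume is the Gaussian area
$\int e^{-|x|^2/2}$. The Gaussian area of \eqref{eq:product} in case (G), and
its volume in case (S), are constant multiples of the $\bar g$-length of the
profile. The immersion is a union of principal orbits of the compact group
$\prod_{j\geq1}\mathrm{SO}(k_j+1)$. By the theorem of Hsiang--Lawson
\cite{HsiangLawson}, such an immersion is minimal if it is stationary under
invariant variations. Hence \eqref{eq:product} is a self-shrinker, respectively
minimal, whenever the profile is an unparametrized geodesic of $\bar g$.

We use conformal coordinates $W$ on $\cY$, centered at $y^*$ and taking values
in a Euclidean plane. In case (G) let $y=y^*+W$. In case (S) let
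\begin{equation}\label{eq:stereo}
 y=\frac{(1-\eta|W|^2/4)\,y^*+W}{1+\eta|W|^2/4},\qquad W\perp y^*.
\end{equation}
Denote by $W_j$ the component of $W$ along the $y_j$-axis. In both cases
\[
 \bar g=F^2\bigl(m\,|dW|^2+d\theta^2\bigr),\qquad
 m=\bigl(1+W_0-\eta|W|^2/4\bigr)^{-2}.
\]

Up to parametrization, the geodesics are the orbits on the zero level of the
Hamiltonian $\frac12|p_W|^2+\frac12m(p_\theta^2-F^2)$. The momentum $p_\theta$
is conserved. Take $p_\theta=\sqrt{1-4\varepsilon^2}$, write $W=\varepsilon w$,
and multiply the time by $\sqrt2$. The equations become
\begin{equation}\label{eq:reduced}
 \ddot w=-\nabla U_\varepsilon(w),\qquad
 \tfrac12|\dot w|^2+U_\varepsilon(w)=0,\qquad
 \dot\theta=\sqrt{\frac{1-4\varepsilon^2}2}\;m(\varepsilon w),
\end{equation}
where
\begin{equation}\label{eq:U}
 U_\varepsilon(w)=m(\varepsilon w)
 \left(\frac{1-F(\varepsilon w)^2}{4\varepsilon^2}-1\right).
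\end{equation}

\subsection{The averaged function}

Identify the $w$-plane isometrically with $\RR^2$. For $Z\in\CC^2$ with
$|Z|^2=2$, put $w_Z(t)=\re(Ze^{it})$. These loops form a three-sphere $\cZ$,
on which time translation acts by the Hopf action. Angle brackets denote the
mean over $t\in\RR/2\pi\ZZ$.

\begin{lemma}[A nondegenerate ellipse]\label{lm:average}
The potential $U_\varepsilon(w)$ is real analytic in $(\varepsilon,w)$ for
bounded $w$ and small $|\varepsilon|$, and
\[
 U_\varepsilon=\tfrac12|w|^2-1+\varepsilon U_3+\varepsilon^2U_4
 +O(\varepsilon^3),
\]
where $U_3$ is an odd cubic polynomial. With $G=\nabla U_3$, define a function
on $\cZ/S^1\cong S^2$ by
\begin{equation}\label{eq:K}
 \cK(Z)=\av{U_4(w_Z)+\tfrac16|G(w_Z)|^2}-\tfrac23\bigl|\av{G(w_Z)}\bigr|^2.
\end{equation}
Then $\cK$ has a nondegenerate critical point $Z_*$ such that $\re Z_*$ and
$\im Z_*$ are linearly independent and $\cK_*:=\cK(Z_*)>-1$.
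\end{lemma}

\begin{proof}
See Appendix \ref{ap2}.
\end{proof}

\begin{proposition}[Oval orbits and their phase increment]\label{pr:oval}
For small $\varepsilon>0$, the first two equations of \eqref{eq:reduced} have a
periodic solution, depending smoothly on $\varepsilon$, that traces an embedded
closed curve once per period. As $\varepsilon\to0$ it converges smoothly to
$w_{Z_*}$. The increment of $\theta$ over one period is
\begin{equation}\label{eq:increment}
 \Delta(\varepsilon)
 =\sqrt2\,\pi\bigl(1-2(1+\cK_*)\varepsilon^2+O(\varepsilon^3)\bigr).
\end{equation}
\end{proposition}

\begin{proof}
We use the variational form of Lyapunov--Schmidt reduction; compare
\cite{ACE}. For $w\in H^1(\RR/2\pi\ZZ;\RR^2)$ and $T>0$, let
\[
 \cA_\varepsilon(w,T)=\av{\frac{|w'|^2}{2T}-T\,U_\varepsilon(w)}.
\]
This is smooth in $(\varepsilon,w,T)$ near $\{0\}\times\cZ\times\{1\}$. At a
critical point, the loop $t\mapsto w(t/T)$ solves the first equation of
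\eqref{eq:reduced}, and the vanishing of $\partial_T\cA_\varepsilon$ says that
its conserved energy is zero.

The set $\cZ\times\{1\}$ is a critical manifold of $\cA_0$, with critical value
$1$. Along it, the Hessian splits according to Fourier modes, and $T$ couples
only to the modes $\pm1$. On a mode $j\neq\pm1$ the Hessian is $j^2-1$ times
the mean-square form. On the modes $\pm1$, with $Z\in\CC^2$ unrestricted,
\[
 \cA_0(w_Z,T)=\tfrac14|Z|^2(T^{-1}-T)+T.
\]
As a function of $(|Z|^2,T)$, this has a nondegenerate critical point at
$(2,1)$. Thus the Hessian is invertible on the orthogonal complement of the
tangent space of $\cZ\times\{1\}$.

By the implicit function theorem, there is a unique small
$\zeta(\varepsilon,Z)$ in this complement such that the differential of
$\cA_\varepsilon$ at $(w_Z,1)+\zeta$ vanishes on the complement. It is smooth,
and $\zeta(0,Z)=0$. Put
\[
 \Phi_\varepsilon(Z)=\cA_\varepsilon\bigl((w_Z,1)+\zeta(\varepsilon,Z)\bigr).
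\]
For small $\varepsilon$ the graph of $\zeta$ is transverse to these
complements, so critical points of $\Phi_\varepsilon$ give critical points of
$\cA_\varepsilon$. By uniqueness of $\zeta$, the function $\Phi_\varepsilon$
descends to $\cZ/S^1$.

Since $U_3$ is an odd cubic, $\av{U_3(w_Z)}=0$ and $G(w_Z)=G_0+G_2$, where
$G_0$ is constant and $G_2$ has only the modes $\pm2$. The Hessian equals $-1$
and $3$ on these modes. Hence
\[
 \zeta=\varepsilon(\zeta_1,0)+O(\varepsilon^2),\qquad
 \zeta_1=-G_0+\tfrac13G_2,
\]
and
\[
 \Phi_\varepsilon
 =1-\varepsilon^2\av{U_4(w_Z)+\tfrac12G(w_Z)\cdot\zeta_1}+O(\varepsilon^3)
 =1-\varepsilon^2\cK+O(\varepsilon^3).
\]
The second equality uses $\av{|G_2|^2}=\av{|G(w_Z)|^2}-|G_0|^2$. The function
$(1-\Phi_\varepsilon)/\varepsilon^2$ thus extends smoothly to $\varepsilon=0$,
where it equals $\cK$. The nondegenerate critical point of Lemma
\ref{lm:average} persists, and we obtain a smooth family of critical points
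$(w_\varepsilon,T_\varepsilon)$ starting at $(w_{Z_*},1)$. By the differential
equation, $w_\varepsilon\to w_{Z_*}$ in every $C^k$. The limit is an embedded
ellipse, so $w_\varepsilon$ is embedded for small $\varepsilon$.

The critical value is a smooth function
$h(\varepsilon)=1-\cK_*\varepsilon^2+O(\varepsilon^3)$. In terms of
$W=\varepsilon w$,
\[
 \varepsilon^2\cA_\varepsilon
 =\av{\frac{|W'|^2}{2T}-\frac T4\,m(W)\bigl(1-F(W)^2\bigr)}
 +\varepsilon^2\,T\av{m(W)}.
\]
When we differentiate this along the family of critical points, only the
explicit dependence on $\varepsilon$ contributes. Therefore
\[
 T_\varepsilon\av{m(\varepsilon w_\varepsilon)}
 =\frac1{2\varepsilon}\frac d{d\varepsilon}\bigl(\varepsilon^2h\bigr)
 =1-2\cK_*\varepsilon^2+O(\varepsilon^3).
\]
By \eqref{eq:reduced}, $\Delta(\varepsilon)$ is this quantity multiplied by
$\sqrt2\,\pi\sqrt{1-4\varepsilon^2}$, which gives \eqref{eq:increment}.
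\end{proof}

\subsection{Closing and topology}

\begin{proof}[Proof of Theorems B and C]
Since $\cK_*>-1$, formula \eqref{eq:increment} shows that $\Delta/2\pi$ maps an
interval $(0,\varepsilon_1)$ homeomorphically onto an interval
$(1/\sqrt2-\varepsilon_0,1/\sqrt2)$. Given $p,q$ as in \eqref{eq:window}, take
the $\varepsilon\in(0,\varepsilon_1)$ with $\Delta(\varepsilon)=2\pi p/q$.

The curve $y(t)$ runs once per period around the boundary of a smooth disc
$D_\varepsilon\subset\cY$. Two points of the profile can coincide only if their
times differ by $k$ periods with $kp/q\in\ZZ$, that is, with $q\mid k$. The
profile is therefore an embedded closed curve $K$ on
$\partial D_\varepsilon\times S^1$. It winds $q$ times around the first factor
and $p$ times around the second. All $y_j$ are positive, so \eqref{eq:product}
is an embedding of $S^1\times S^{n-1}$, respectively of
$S^1\times S^{k_1}\times S^{k_2}$.

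Let $\mathcal O$ be the part of the ambient space where $y_j>0$ for all
$j\geq1$, and write $z=y_0e^{i\theta}$, now allowing $z=0$. The functions
\[
 (z,\log y_1)\quad\text{in case (G)},\qquad
 \Bigl(\frac z{\sqrt{y_1^2+y_2^2}},\log\frac{y_1}{y_2}\Bigr)
 \quad\text{in case (S)},
\]
together with the $\xi_j$, identify $\mathcal O$ with
$\RR^3\times\prod_{j\geq1}S^{k_j}$. In this $\RR^3$, the set
$D_\varepsilon\times S^1$ is a solid torus of revolution. Thus $K$ is a $(p,q)$
torus knot, and our submanifold is $K\times\prod_{j\geq1}S^{k_j}$. Its
complement in $\mathcal O$ has group
\[
 \pi_1(\RR^3\setminus K)\times\prod_{j\geq1}\pi_1(S^{k_j}).
\]
In case (S), the set $\{y_1=y_2=0\}$ has codimension at least four and may be
deleted. The rest of $\{y_j=0\}$ is a connected submanifold of codimension
$k_j+1$. Restoring it has no effect if $k_j\geq2$, and kills exactly the factor
$\pi_1(S^{k_j})$ if $k_j=1$. The group of the full complement is consequently
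\[
 \pi_1(\RR^3\setminus K)=\langle a,b\mid a^p=b^q\rangle.
\]

Finally, let $p/q\to1/\sqrt2$. Then $\varepsilon\to0$, and $p\to\infty$ because
the limit is irrational. By Proposition \ref{pr:oval}, $y\to y^*$ and
$\dot\theta\to1/\sqrt2$ uniformly, with all derivatives. So the second
fundamental forms remain bounded. The $\bar g$-length of $K$ is
$2\pi p\,(1+o(1))$, and hence the Gaussian area, respectively the volume, tends
to infinity.
\end{proof}

\begin{remark}
We have not estimated $\varepsilon_0$ or the first prime in $\cN$. In
particular, the argument does not decide whether the spun torus of the trefoil
is a self-shrinker. Nor does it address area bounds in $\Sphere^4$ for a fixed
genus greater than one.
\end{remark}

\appendix

\section{Period Integrals at the Clifford Torus}\label{ap1}

This appendix contains the expansion of the phase map. The notation is that of
Section \ref{se1}.

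\begin{proof}[Proof of Lemma \ref{lm:phase}]
The integrals defining $T_i$ and $\omega_i$ are taken over $[0,2\pi]$, and their
integrands are real analytic in $(\varphi,A,B)$ for $(A,B)$ near $(s,0)$. They
are even in $B$; for $i=2$, substitute $\varphi\mapsto\varphi+\pi$. Hence they
are real analytic in $\lambda$, and it suffices to compute them up to
$o(|\lambda|)$. We write $\simeq$ for equality up to such a term.

We have $\hat u=s(1-\lambda_1\cos^2\varphi)$ and
$\hat v=s\sqrt{\lambda_2}\cos\varphi$. Thus
\begin{align*}
 \Omega_1^{-1}&\simeq\sqrt2\,s^{-3/2}
 \bigl(1+\tfrac14\lambda_1(1+\cos^2\varphi)+\lambda_1\cos^2\varphi
 +\tfrac12\lambda_2\bigr),\\
 \Omega_2^{-1}&\simeq s^{-3/2}
 \bigl(1+\tfrac12\sqrt{\lambda_2}\cos\varphi
 +\tfrac38\lambda_2\cos^2\varphi+\lambda_1
 +\tfrac12\lambda_2\cos^2\varphi\bigr).
\end{align*}
Integration gives
\[
 T_1\simeq2\sqrt2\,\pi s^{-3/2}\bigl(1+\tfrac78\lambda_1+\tfrac12\lambda_2\bigr),
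 \qquad
 T_2\simeq2\pi s^{-3/2}\bigl(1+\lambda_1+\tfrac7{16}\lambda_2\bigr).
\]
Since $s^2=\frac{25}4$ and $d^2=\frac94$, we also have
$c\simeq3\bigl(1-\frac{25}{16}\lambda_1-\frac{25}{18}\lambda_2\bigr)$ and
\[
 \frac{g_1}{3c}\simeq\frac14\Bigl(1+\frac{25}8\lambda_1\cos^2\varphi\Bigr),
 \qquad
 \frac{g_2}{3c}\simeq\frac49\Bigl(1+\frac{25}9\lambda_2\cos^2\varphi\Bigr).
\]
The probability densities $(T_i\Omega_i)^{-1}$ tend uniformly to $1/2\pi$, so
the corresponding means of $\cos^2\varphi$ tend to $\frac12$. It follows that
\[
 \frac\omega{3c}\simeq\frac{25}{36}
 \Bigl(1+\frac9{16}\lambda_1+\frac89\lambda_2\Bigr),
 \qquad
 \omega\simeq s^2\Bigl(1-\lambda_1-\frac12\lambda_2\Bigr).
\]
Therefore
\[
 \frac{\omega T_1}{2\pi}\simeq\sqrt5\Bigl(1-\frac{\lambda_1}8\Bigr),\qquad
 \frac{\omega T_2}{2\pi}\simeq\sqrt{\frac52}\Bigl(1-\frac{\lambda_2}{16}\Bigr),
\]
which is \eqref{eq:nu}.

The function $\hat u$ ranges over an interval of length $s\lambda_1$, and
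$\hat v^2$ over one of length $s^2\lambda_2$. Hence
$\max g_i-\min g_i=O(\lambda_i)$. Since $\omega_i$ is a mean of $g_i$ and $E_i$
is periodic, $\sup|E_i|\leq T_i(\max g_i-\min g_i)=O(\lambda_i)$.
\end{proof}

\section{Calculation of the Averaged Function}\label{ap2}

We prove Lemma \ref{lm:average}, in the notation of Section \ref{se4}.

\subsection{Expansion of the potential}

On the $W$-plane define
\[
 \ell=W_0,\qquad R=|W|^2,\qquad C=\sum_j\frac{W_j^3}{y_j^*},\qquad
 \bq=\tfrac13\nabla C.
\]
In case (G), $\bq$ is the vector $(W_j^2/y_j^*)_j$. In case (S) it is the
projection of that vector onto $(y^*)^\perp$, and the inner product of that
vector with $y^*$ is $R$. Thus in both cases
\begin{equation}\label{eq:identities}
\begin{gathered}
 \sum_j\frac{W_j^4}{k_j}=|\bq|^2+\eta R^2,\qquad
 |\nabla\ell|^2=1-\eta,\\
 \nabla\ell\cdot\bq=\ell^2-\eta R,\qquad W\cdot\bq=C.
\end{gathered}
\end{equation}
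By the definition of $F$ and \eqref{eq:stereo},
\[
 \log F=
 \begin{cases}
 \displaystyle\sum_jk_j\log\Bigl(1+\frac{W_j}{y_j^*}\Bigr)-y^*\cdot W-\frac R2
 &\text{in case (G)},\\[3mm]
 \displaystyle\sum_jk_j\log\Bigl(1+\frac{W_j}{y_j^*}-\frac{\eta R}4\Bigr)
 -n\log\Bigl(1+\frac{\eta R}4\Bigr)&\text{in case (S)}.
 \end{cases}
\]
Expanding, and using $y^*\cdot W=0$ in case (S), we find in both cases
\begin{align*}
 \log F&=-R+\tfrac13C-\tfrac14|\bq|^2-\tfrac\eta2R^2+O(|W|^5),\\
 \tfrac14(1-F^2)&=\tfrac12R-\tfrac16C+\tfrac18|\bq|^2+\tfrac{\eta-2}4R^2
 +O(|W|^5),\\
 m&=1-2\ell+3\ell^2+\tfrac\eta2R+O(|W|^3).
\end{align*}
In particular, \eqref{eq:U} is analytic across $\varepsilon=0$. From now on
$\ell,R,C,\bq$ are evaluated at $w$. The expansion in Lemma \ref{lm:average}
holds with
\begin{align*}
 U_3&=\ell(2-R)-\tfrac16C,\\
 U_4&=\bigl(3\ell^2+\tfrac\eta2R\bigr)\bigl(\tfrac12R-1\bigr)+\tfrac13\ell C
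 +\tfrac18|\bq|^2+\tfrac{\eta-2}4R^2.
\end{align*}
Hence $G=(2-R)\nabla\ell-2\ell w-\frac12\bq$, and \eqref{eq:identities} gives
\[
 |G|^2=(1-\eta)(2-R)^2+\eta R(2-R)+9\ell^2R-10\ell^2+2\ell C+\tfrac14|\bq|^2.
\]
Adding, we obtain
\begin{equation}\label{eq:sum}
\begin{split}
 U_4+\tfrac16|G|^2={}&3\ell^2R+\tfrac23\ell C+\tfrac16|\bq|^2
 +\tfrac{\eta-2}6R^2\\
 &-\tfrac{14}3\ell^2+\bigl(\tfrac\eta2-\tfrac23\bigr)R+\tfrac23(1-\eta).
\end{split}
\end{equation}

\subsection{Adapted coordinates}

Put $\alpha=\sqrt{1-\eta}$ and $\beta=\eta/\alpha$. Then
\[
 \alpha\beta=\eta,\qquad\alpha+\beta=\frac1\alpha,\qquad
 \alpha-\beta=\frac{1-2\eta}\alpha>0.
\]
Let $(X,Y)$ be the standard coordinates of $w$ in case (G). In case (S) let
them be its coordinates in the orthonormal basis
\[
 (\alpha,-\beta y_1^*,-\beta y_2^*),\qquad
 \frac{(0,y_2^*,-y_1^*)}{\sqrt{n-1}}.
\]
In both cases $\ell=\alpha X$ and
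\begin{align*}
 C&=(\alpha-\beta)X^3-3\beta XY^2+\delta Y^3,\\
 \bq&=\bigl((\alpha-\beta)X^2-\beta Y^2,\,-2\beta XY+\delta Y^2\bigr),
\end{align*}
where
\[
 \delta=\frac1{\sqrt{n-1}}\quad\text{in case (G)},\qquad
 \delta=\frac{k_2-k_1}{\sqrt{k_1k_2(n-1)}}\quad\text{in case (S)}.
\]
In case (S) we have $|k_2-k_1|\leq n-3$ and $k_1k_2\geq n-2$, so that
$\delta^2\leq\frac{n-3}{n-1}\leq\frac{n-2}n$. Hence in both cases
\begin{equation}\label{eq:range}
 0\leq\eta\leq\tfrac13,\qquad\delta^2\leq1-2\eta.
\end{equation}
The quartic part of \eqref{eq:sum} becomes
\[
 \frac{21-28\eta+\beta^2}6X^4+\Bigl(\frac73-5\eta+\beta^2\Bigr)X^2Y^2
 +\frac{2\delta(\alpha-\beta)}3XY^3+\frac{\eta-2+\beta^2+\delta^2}6Y^4.
\]

\subsection{The critical point}

For $Z=(Z_1,Z_2)\in\cZ$, set
\[
 I=|Z_1|^2,\qquad J=|Z_2|^2,\qquad S=\re(Z_1\overline{Z_2}),
\]
so that $I+J=2$ and $S^2\leq IJ$. The inequality is strict exactly when
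$\re Z$ and $\im Z$ are linearly independent. Near such a point $(J,S)$ are
local coordinates on $\cZ/S^1$. Along $w_Z$ we have $\av R=1$ and
\begin{gather*}
 \av{X^2}=\frac I2,\qquad\av{XY}=\frac S2,\qquad\av{Y^2}=\frac J2,\\
 \av{X^4}=\frac{3I^2}8,\quad\av{X^2Y^2}=\frac{IJ+2S^2}8,\quad
 \av{XY^3}=\frac{3JS}8,\quad\av{Y^4}=\frac{3J^2}8.
\end{gather*}
Consequently
\begin{align*}
 48\av{U_4+\tfrac16|G|^2}={}&3(21-28\eta+\beta^2)I^2
 +(14-30\eta+6\beta^2)(IJ+2S^2)\\
 &+12\delta(\alpha-\beta)JS+3(\eta-2+\beta^2+\delta^2)J^2\\
 &-112(1-\eta)I-8\eta,\\
 4\av G={}&\bigl(5\alpha J-6\alpha+2\beta,\ -(4\alpha-2\beta)S-\delta J\bigr).
\end{align*}
Substituting these expressions and $I=2-J$ into \eqref{eq:K} yields
\[
\begin{split}
 48\,\cK={}&-44+4\beta^2+(8+4\eta)J-(7+\eta-\delta^2)J^2\\
 &-4\delta(\alpha+\beta)JS-4(\alpha^2-\beta^2)S^2.
\end{split}
\]
Put
\[
 \Lambda=7+\eta-\delta^2-\frac{\delta^2}{1-2\eta}.
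\]
By \eqref{eq:range}, $\Lambda\geq5+3\eta$. Completing the square in $S$, we get
\[
 48\,\cK=-44+4\beta^2+(8+4\eta)J-\Lambda J^2
 -4(\alpha^2-\beta^2)\left(S+\frac{\delta J}{2(\alpha-\beta)}\right)^2.
\]
This polynomial has a nondegenerate maximum at
\[
 J_*=\frac{4+2\eta}\Lambda\in\Bigl(0,\frac45\Bigr],\qquad
 S_*=-\frac{\delta J_*}{2(\alpha-\beta)}.
\]
Using \eqref{eq:range} once more,
\[
 S_*^2\leq\frac{1-\eta}{4(1-2\eta)}J_*^2\leq\frac12J_*^2<(2-J_*)J_*.
\]
So $(J_*,S_*)$ is attained at a point $Z_*\in\cZ$ with linearly independent
real and imaginary parts, and this point is a nondegenerate critical point of
$\cK$ on $\cZ/S^1$. Finally,
\[
 48(1+\cK_*)=4+4\beta^2+(4+2\eta)J_*>0.
\]
This proves Lemma \ref{lm:average}. \qed

For self-shrinking tori in $\RR^4$, one has $\eta=0$ and $\delta=1$. Then
$(J_*,S_*)=(\frac45,-\frac25)$, and \eqref{eq:increment} reads
$\Delta(\varepsilon)=\sqrt2\,\pi\bigl(1-\frac3{10}\varepsilon^2
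+O(\varepsilon^3)\bigr)$.

\end{document}
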